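\documentclass[12pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks, linktocpage, citecolor=blue, linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ol}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{propositionA}[theoremA]{Proposition}
\theoremstyle{definition}
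\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Finite groups of automorphisms of $\C^n$]{Finite groups of holomorphic automorphisms of $\C^n$ without small linear representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite group of holomorphic automorphisms of $\C^n$ need not be isomorphic to a subgroup of $\GL_n(\C)$. For every large $n$, we construct one whose faithful complex representations all have dimension at least $n^{(\log_2 n)/11}$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Aut(\C^n)$ denote the group of holomorphic automorphisms of $\C^n$. For $n\geq2$, this group is infinite-dimensional and extremely flexible, see \cite{RR88,AL92}. The \emph{linearization problem} asks whether its finite, or more generally reductive, subgroups are nevertheless conjugate to subgroups of $\GL_n(\C)$. The first counterexamples in the algebraic setting are due to Schwarz \cite{Sch89}, see also the survey \cite{Kra96}. In the holomorphic setting, Derksen and Kutzschebauch showed in \cite{DK98} that every non-trivial reductive group has non-linearizable actions on $\C^n$ for large $n$.

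\medskip

These results compare actions up to conjugacy, and they do not tell which groups can act in a given dimension. They leave open the following weak form of the linearization problem:
\begin{center}
\emph{Is every finite subgroup of $\Aut(\C^n)$ isomorphic to a subgroup of $\GL_n(\C)$?}
\end{center}
The answer is positive for a group with a fixed point, because such a group acts faithfully on the tangent space at that point. By Smith theory, this covers $p$-groups. It follows that the answer is also positive for abelian groups, as these have rank at most $n$. Moreover, Mundet i Riera proved in \cite{Mun19} that every finite group of diffeomorphisms of $\R^{2n}$ has an abelian subgroup of index bounded in terms of $n$. Inducing from this subgroup, we see that there is a smallest integer $r(n)$ such that every finite subgroup of $\Aut(\C^n)$ embeds into $\GL_{r(n)}(\C)$. The question is whether $r(n)=n$.

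\medskip

Similar questions have been studied in topology. Guazzi, Mecchia and Zimmermann proved in \cite{GMZ11} that a finite group acting smoothly and faithfully on an acyclic manifold of dimension $n\in\{3,4\}$ embeds into $\mathrm{O}(n)$. In \cite{Zim17}, Zimmermann gave finite groups that act topologically on a sphere $S^n$ and do not embed into $\mathrm{O}(n+1)$. To our knowledge, no value of $n$ with $r(n)>n$ was known.

\medskip

In this article, we answer the question negatively, and we show that $r(n)$ grows faster than any polynomial.

\subsection{Main results}

For an odd prime $q$ and an integer $k\geq1$, consider the central product
\[
\Gamma_{q,k}=\SL_2(\F_q)^k\big/\{(\epsilon_1,\dots,\epsilon_k)\in\{\pm1\}^k\mid \epsilon_1\cdots\epsilon_k=1\}.
\]

\begin{theoremA}\label{thm:main}
Let $q>5$ be a prime with $q\equiv5\pmod{24}$ and let $k\geq1$. Then the following hold:
\begin{enumerate}
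\item The group $\Gamma_{q,k}$ embeds into $\Aut(\C^n)$ for every $n\geq kq^9+2^k$.
\item Every faithful complex representation of $\Gamma_{q,k}$ has dimension at least $\left(\frac{q-1}{2}\right)^k$.
\end{enumerate}
Moreover, $r(n)\geq n^{(\log_2n)/11}$ for all sufficiently large $n$.
\end{theoremA}

For instance, $q=29$ and $k=13$ give $r(n)>n$ for $n=2\cdot10^{14}$. We have made no attempt to lower this dimension.

\medskip

The group $\SL_2(\F_q)$ has no non-trivial complex representation of dimension two when $q>5$. Theorem~\ref{thm:main} rests on the fact that it does have a substitute for one, namely an equivariant vector bundle of rank two over an affine space.

\begin{theoremA}\label{thm:bundle}
Let $q>5$ be a prime with $q\equiv5\pmod{24}$. There exist a faithful holomorphic action of $\PSL_2(\F_q)$ on $\C^m$, with $m\leq q^9$, and a holomorphic action of $\SL_2(\F_q)$ on $\C^m\times\C^2$ of the form
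\[
g\cdot(x,v)=(gx,\,c(g,x)v),\qquad c(g,x)\in\GL_2(\C),
\]
such that $c(-1,x)=-1$ for every $x\in\C^m$.
\end{theoremA}

The base $\C^m$ is large. However, when we form external tensor powers of this bundle, the dimensions of the bases add up while the ranks multiply. The contribution of the base therefore becomes negligible.

\medskip

The action on $\C^m$ in Theorem~\ref{thm:bundle} cannot have a fixed point. We obtain it from the following auxiliary statement, which is a holomorphic version of a construction of Conner and Floyd \cite{CF59}. We include a complete proof.

\begin{propositionA}\label{prop:stabilizers}
Every finite group $G$ acts holomorphically on some $\C^m$, with $m\leq4|G|^3$, in such a way that all stabilizers have prime power order.
\end{propositionA}

Our automorphisms arise from a limit process. We do not settle the corresponding question for \emph{polynomial} automorphisms (see Remark~\ref{rmk:polynomial}).

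\subsection{Plan of the article}

In Section~\ref{s:prelim}, we collect the results from complex analysis and group theory that we use.

\medskip

In Section~\ref{s:stabilizers}, we prove Proposition~\ref{prop:stabilizers}. As in \cite{CF59}, we iterate an equivariant self-map of degree zero of a sphere, which here is replaced by an affine quadric. The thickening of this map to an open embedding is in the spirit of the Runge tubes of Forstneri\v{c} and Wold \cite{FW20}. We identify the limit with $\C^m$ by the usual exhaustion argument of Anders\'en--Lempert theory, compare \cite{Wol10}.

\medskip

In Section~\ref{s:graph}, we construct the bundle of Theorem~\ref{thm:bundle} topologically. We first define it over a graph with an action of $\PSL_2(\F_q)$, modelled on those used by Oliver and Segev in \cite{OS02}, and then extend it by obstruction theory. The underlying phenomenon, that a map $BG\to B\mathrm{SU}(2)$ need not come from a homomorphism, is well known in homotopy theory, see \cite{Ada78}.

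\medskip

Finally, we prove Theorem~\ref{thm:bundle} and Theorem~\ref{thm:main} in Section~\ref{s:proofs}.

\subsection{Notations and conventions}
\begin{itemize}
\item The trivial group counts as a group of prime power order.
\item If a group $H$ acts on $X$, then $X^H$ denotes the set of fixed points.
\item We write $\B_r\subset\C^n$ for the open ball of radius $r$ centred at the origin, and $D\Subset D'$ if $D$ is relatively compact in $D'$.
\item An \emph{open embedding} is an injective holomorphic map between complex manifolds of the same dimension. It is biholomorphic onto an open subset.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Runge subsets}

An open subset $D$ of a complex manifold $M$ is \emph{Runge} in $M$ if the restrictions of the functions in $\Ol(M)$ are dense in $\Ol(D)$ for locally uniform convergence.

\begin{remark}\label{rmk:runge}
\begin{enumerate}
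\item Let $D\subset D'\subset M$ be open. If $D$ is Runge in $M$, then it is Runge in $D'$. If $D$ is Runge in $D'$ and $D'$ is Runge in $M$, then $D$ is Runge in $M$.
\item An increasing union of Runge subsets is Runge.
\item Let $M\subset\C^N$ be a closed submanifold and let $D$ be its intersection with an open ball. Then polynomials are dense in $\Ol(D)$, by Cartan's extension theorem and Taylor expansion.
\end{enumerate}
\end{remark}

\begin{theorem}[{\cite[Theorem 2.1]{AL92}}]\label{thm:AL}
Let $n\geq2$ and let $f\colon\B_r\to\C^n$ be an open embedding whose image is Runge in $\C^n$. Then $f$ is a locally uniform limit on $\B_r$ of automorphisms of $\C^n$.
\end{theorem}

\subsection{Oka principles}

Recall that a homogeneous space of a complex Lie group is an Oka manifold, see \cite[Chapter 5]{For17}.

\begin{theorem}\label{thm:Oka}
Let $X$ be a Stein manifold. Then the following hold:
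\begin{enumerate}
\item \textup{(\cite{Gra58})} If $X$ is contractible, then every holomorphic principal bundle and every holomorphic vector bundle over $X$ is trivial.
\item \textup{(\cite[Theorem 5.4.4]{For17})} Let $X'\subset X$ be a closed complex submanifold and let $Y$ be an Oka manifold. If a holomorphic map $X'\to Y$ extends continuously to $X$, then it extends holomorphically to $X$.
\item \textup{(\cite{KLS21})} Let a finite group $H$ act holomorphically on $X$ and on a complex manifold $Y$. Suppose that every component of $Y^{H'}$ is Oka, for every subgroup $H'\subset H$. Then every continuous equivariant map $X\to Y$ is homotopic to a holomorphic equivariant map.
\item \textup{(\cite{HK95})} Let a finite group $H$ act holomorphically on $X$. Then every topological complex $H$-vector bundle over $X$ is equivariantly isomorphic to a holomorphic $H$-vector bundle.
\end{enumerate}
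\end{theorem}

\subsection{Subgroups of $\PSL_2(\F_q)$}

The following facts are classical.

\begin{lemma}[{see \cite[II.8]{Hup67}}]\label{lem:Dickson}
Let $q>5$ be a prime with $q\equiv5\pmod{24}$ and let $G=\PSL_2(\F_q)$.
\begin{enumerate}
\item The group $G$ contains cyclic subgroups $U$, $T_1$ and $T_2$ of orders $q$, $\frac{q-1}2$ and $\frac{q+1}2$, and the normalizer of $U$ is $B=U\rtimes T_1$. The order of $T_1$ is twice an odd number and is prime to $3$. The order of $T_2$ is odd and divisible by $3$.
\item For $i\in\{1,2\}$, all non-trivial subgroups of $T_i$ have the same normalizer $D_i$, which is dihedral of order $2|T_i|$.
\item All involutions of $G$ are conjugate. A Sylow $2$-subgroup $F$ is isomorphic to $(\Z/2)^2$, and its normalizer $A$ is isomorphic to the alternating group $\mathfrak A_4$.
\item Every subgroup of prime power order is conjugate to $U$, to $F$, or to a subgroup of $T_1$ or $T_2$.
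\end{enumerate}
\end{lemma}

\section{Actions on $\C^m$ with small stabilizers}\label{s:stabilizers}

In this section, $H$ is a finite group whose order is not a prime power. Let $V_\R$ be the sum of two copies of the orthogonal complement of the constants in $\R[H]$, and let $S\subset V_\R$ be the unit sphere. Set $V=V_\R\otimes\C$, let $Q$ be the complexification of the Euclidean quadratic form, and put
\[
Y=\{y\in V\mid Q(y)=1\},\qquad Z=Y\times\C\times V.
\]
We let $H$ act trivially on the factor $\C$. Since $V^H=0$, we have $Z^H=\varnothing$. The dimension of $Z$ is $n:=4(|H|-1)$. For $R>0$, we denote by $Z_R$ the intersection of $Z$ with the open ball of radius $R$ in $V\times\C\times V$, for an invariant Hermitian norm.

\subsection{A self-map of degree zero}

\begin{lemma}\label{lem:degree zero}
There exists a holomorphic $H$-equivariant map $g\colon Y\to Y$ which is homotopic, as a non-equivariant map, to a constant.
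\end{lemma}

\begin{proof}
We first construct an equivariant map $S\to S$ of degree zero. Let $P$ be a Sylow subgroup of $H$. As $P\neq H$, we have $\dim V_\R^P\geq2$. The projection of the characteristic function of $P$ to the complement of the constants has stabilizer exactly $P$. Hence the points with stabilizer $P$ form a non-empty open subset of the positive-dimensional sphere $S^P$.

Let $x$ be such a point. Choose a geodesic disc $\Delta$ around $x$ whose $[H:P]$ translates are disjoint, and identify it $P$-equivariantly with the unit disc of $x^\perp$. Let $\sigma$ be the identity of $x^\perp$, or the reflection in a non-zero $P$-fixed vector of $x^\perp$. Define $\Delta\to S$ by
\[
u\longmapsto
\begin{cases}
(2|u|-1)\,u/|u|\in\Delta & \text{if }\frac12\leq|u|\leq1,\\
-\cos(2\pi|u|)\,x+\sin(2\pi|u|)\,\sigma(u)/|u| & \text{if }|u|\leq\frac12.
\end{cases}
\]
This map is continuous, $P$-equivariant, and equal to the identity on $\partial\Delta$. Extend it equivariantly to the translates of $\Delta$, and by the identity elsewhere. The resulting self-map of $S$ has degree $1\pm[H:P]$, and the two choices of $\sigma$ give the two signs.

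We can perform any finite number of these modifications on disjoint orbits of discs. The indices of the Sylow subgroups of $H$ have no common factor, so we can reach degree zero. By Hopf's theorem, the map so obtained is null-homotopic.

The quadric $Y$ retracts equivariantly onto $S$, so there is a continuous equivariant null-homotopic map $Y\to Y$. For a subgroup $H'\subset H$, the set $Y^{H'}$ is empty or homogeneous under the complex orthogonal group of $V^{H'}$. We conclude by Theorem~\ref{thm:Oka}(3).
\end{proof}

From now on, we fix such a map $g$. Since it is null-homotopic, it extends continuously to $V$. By Theorem~\ref{thm:Oka}(2), it extends to a holomorphic map $\hat g\colon V\to Y$, which is not equivariant.

\subsection{Embedding $Z_R$ into a copy of $\C^n$}

\begin{lemma}\label{lem:Omega}
There exists a Runge open subset $\Omega\subset Z$ which is biholomorphic to $\C^n$ and contains $(g(y),0,y)$ for every $y\in Y$.
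\end{lemma}

\begin{proof}
Fix $y_0\in Y$ and set $o=(y_0,0)\in Y\times\C$. The automorphisms
\[
(y,t)\mapsto(\exp(t\xi)y,t),\qquad (y,t)\mapsto(y,t+\ell(y-y_0)),\qquad (y,t)\mapsto(y,at),
\]
where $\xi\in\mathfrak{so}(V)$, $\ell\in V^*$ and $a\in\C^*$, fix $o$. Their differentials at $o$ include all transvections between the two summands of $T_{y_0}Y\oplus\C$, together with the scalings of the second summand. Thus they generate $\GL(T_{y_0}Y\oplus\C)$. So there is an automorphism $\varphi$ of $Y\times\C$ which fixes $o$ and has differential $\frac12\mathrm{id}$ there.

Let $N$ be the intersection of $Y\times\C$ with a ball around $o$, so small that $|\varphi(z)-o|\leq\frac35|z-o|$ on $N$. By Remark~\ref{rmk:runge}, the basin $\Omega_0=\bigcup_j\varphi^{-j}(N)$ is Runge in $Y\times\C$. It is biholomorphic to an affine space by the classical linearization argument, see \cite{RR88}. Indeed, let $\kappa$ be a chart centred at $o$. Since $2\cdot(3/5)^2<1$, the maps $2^j\kappa\circ\varphi^j$ converge on $\Omega_0$ to a map $\Psi$. This map is biholomorphic near $o$ and satisfies $\Psi\circ\varphi=\frac12\Psi$, hence it is bijective.

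By Theorem~\ref{thm:Oka}(1), the pullback by $\hat g$ of the principal bundle $\SO(V)\to Y$, $\gamma\mapsto\gamma y_0$, is trivial. This gives a holomorphic map $\gamma\colon V\to\SO(V)$ with $\gamma(x)y_0=\hat g(x)$. Let $\Omega$ be the image of $\Omega_0\times V$ under the automorphism $(y,t,x)\mapsto(\gamma(x)y,t,x)$ of $Z$. It is Runge, it is biholomorphic to $\C^n$, and it contains $(\hat g(x),0,x)$ for every $x\in V$.
\end{proof}

\begin{lemma}\label{lem:embedding}
For every $R>0$, there exists an $H$-equivariant open embedding $\Phi\colon Z_R\to Z$ such that $\Phi(Z_R)\Subset\Omega$ and $\Phi(Z_R)$ is Runge in $Z$.
\end{lemma}

\begin{proof}
On $V'=\{x\in V\mid |Q(x)-1|<1\}$, set $\tau(x)=\frac12\log Q(x)$, using the principal branch, and define
\[
\mu\colon V'\to Y\times\C,\qquad \mu(x)=(e^{-\tau(x)}x,\ \tau(x)).
\]
If $y\in Y$ and $|t|<\frac14$, then $e^ty\in V'$ and $\mu(e^ty)=(y,t)$. For small $\varepsilon>0$, the formula
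\[
\Phi(y,t,v)=\big(\mu(g(y)+\varepsilon v),\ e^{\varepsilon t}y\big)
\]
defines an equivariant holomorphic map $Z_R\to Z$. As $\varepsilon\to0$, it converges uniformly to $(y,t,v)\mapsto(g(y),0,y)$. By Lemma~\ref{lem:Omega}, this limit sends the closure of $Z_R$ to a compact subset of $\Omega$. Hence $\Phi(Z_R)\Subset\Omega$ for small $\varepsilon$.

If $\Phi(y,t,v)=(y',t',x)$, then
\begin{equation}\label{eq:inverse}
y=e^{-\tau(x)}x,\qquad t=\frac{\tau(x)}{\varepsilon},\qquad v=\frac{e^{t'}y'-\hat g(e^{-\tau(x)}x)}{\varepsilon}.
\end{equation}
So $\Phi$ is an open embedding. On $V'$, the function $\tau$ is a locally uniform limit of polynomials in $Q$. Substituting these for $\tau$ in \eqref{eq:inverse}, we see that $\Phi^{-1}$ is a locally uniform limit on $\Phi(Z_R)$ of holomorphic maps $Z\to V\times\C\times V$. Since polynomials are dense in $\Ol(Z_R)$, it follows that $\Phi(Z_R)$ is Runge in $Z$.
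\end{proof}

\subsection{Passing to the limit}

\begin{proposition}\label{prop:no fixed point}
The group $H$ acts holomorphically on $\C^n$ without fixed point, where $n=4(|H|-1)$.
\end{proposition}

\begin{proof}
Fix a biholomorphism $\psi\colon\C^n\to\Omega$. For $j\geq1$, we construct inductively automorphisms $\theta_j$ of $\C^n$, positive numbers $r_j,R_j,\delta_j$ and maps $\Phi_j\colon Z_{R_j}\to\Omega$. We start with $\theta_1=\mathrm{id}$. Suppose that $\theta_j$ and all data of index less than $j$ are given, and proceed as follows.
\begin{enumerate}
\item Choose $r_j$ so large that $\B_{j+1}\subset\theta_j(\B_{r_j})$ and, if $j\geq2$, that $\Phi_{j-1}(Z_{R_{j-1}})\Subset\psi(\B_{r_j})$.
\item Choose $R_j$ with $\psi(\B_{2r_j})\subset Z_{R_j}$, and let $\Phi_j$ be given by Lemma~\ref{lem:embedding}.
\item Choose $\delta_j$ with the following property. If $u\colon\B_{r_j}\to\C^n$ is holomorphic and $\sup|u-\theta_j|\leq\delta_j$, then the image of $u$ contains $\B_j$ and, if $j\geq2$, the map $u$ is injective on $\psi^{-1}\Phi_{j-1}(Z_{R_{j-1}})$. This is possible by (1), Rouch\'e's theorem and the Cauchy estimates.
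\item Let $f_j=\psi^{-1}\Phi_j\psi\colon\B_{2r_j}\to\C^n$. Choose $\theta_{j+1}\in\Aut(\C^n)$ with
\[
\sup_{\B_{r_j}}|\theta_{j+1}\circ f_j-\theta_j|\leq2^{-j}\min(\delta_1,\dots,\delta_j).
\]
\end{enumerate}
Let us justify (4). The set $\psi(\B_{2r_j})$ is Runge in $\Omega$, hence in $Z$, hence in $Z_{R_j}$. Its image under $\Phi_j$ is therefore Runge in $\Phi_j(Z_{R_j})$, hence in $Z$, hence in $\Omega$. So $f_j$ has Runge image. By Theorem~\ref{thm:AL}, it is a locally uniform limit of automorphisms $\alpha_\nu$. Then $\alpha_\nu^{-1}\circ f_j$ tends to the identity uniformly on $\B_{r_j}$, and we take $\theta_{j+1}=\theta_j\circ\alpha_\nu^{-1}$ for a large $\nu$.

By (1) and (2), each $\Phi_j$ is an equivariant open embedding of $Z_{R_j}$ into $Z_{R_{j+1}}$. The direct limit
\[
X=\varinjlim\big(Z_{R_1}\xrightarrow{\Phi_1}Z_{R_2}\xrightarrow{\Phi_2}\cdots\big)
\]
is a complex manifold on which $H$ acts holomorphically. Since $Z^H=\varnothing$, we have $X^H=\varnothing$.

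It remains to see that $X\simeq\C^n$. View the $Z_{R_j}$ as open subsets of $X$, and set $X_j=\psi(\B_{r_j})\subset Z_{R_j}$. Then $Z_{R_{j-1}}\subset X_j\subset Z_{R_j}$, so the $X_j$ exhaust $X$. Consider $u_j=\theta_j\circ\psi^{-1}\colon X_j\to\C^n$. The restriction of $u_{j+1}$ to $X_j$ is $\theta_{j+1}\circ f_j\circ\psi^{-1}$. By (4), the $u_j$ converge to a holomorphic map $u\colon X\to\C^n$, and $|u-u_j|\leq\delta_j$ on $X_j$ for $j\geq2$. By (3), the map $u$ is injective on every $Z_{R_{j-1}}$ and its image contains every $\B_j$. Thus $u$ is biholomorphic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stabilizers}]
We may assume that $|G|$ is not a prime power. Let $\mathcal S$ be the set of subgroups of $G$ which are generated by two elements and whose order is not a prime power. It has at most $|G|^2$ elements. By Cauchy's theorem, every subgroup whose order is not a prime power contains a member of $\mathcal S$.

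For $H\in\mathcal S$, let $X_H$ be the affine space with $H$-action given by Proposition~\ref{prop:no fixed point}. Set
\[
X_H'=\{f\colon G\to X_H\mid f(hg)=hf(g)\text{ for all }h\in H,\ g\in G\},
\]
with $G$ acting by $(g_0f)(g)=f(gg_0)$. This is a product of $[G:H]$ copies of $X_H$, hence an affine space of dimension less than $4|G|$. If $f$ were fixed by $H$, then so would be $f(1)\in X_H$. So $H$ has no fixed point on $X'_H$, and $\prod_{H\in\mathcal S}X_H'$ has the required properties.
\end{proof}

\section{A bundle of rank two for $\SL_2(\F_q)$}\label{s:graph}

In this section, $q>5$ is a prime with $q\equiv5\pmod{24}$ and $G=\PSL_2(\F_q)$. For a subgroup $K\subset G$, we denote by $\widetilde K$ its preimage in $\widetilde G=\SL_2(\F_q)$. We keep the notation of Lemma~\ref{lem:Dickson}.

\subsection{A graph with contractible fixed sets}

Let $t$ be the involution of $T_1$. After conjugating, we can assume that $t\in F\subset D_1$, and that $A=N_G(F)$ contains the subgroup $C_3$ of order three of $T_2$. Choose an involution $s\in D_2$ and set $C_2=\langle s\rangle$. Since $D_1$ is the centralizer of $t$, we identify $G/D_1$ with the set of involutions of $G$, via $gD_1\mapsto gtg^{-1}$.

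\begin{definition}\label{def:graph}
Let $\Pi$ be the $G$-graph with vertex set $G/B\sqcup G/D_1\sqcup G/A\sqcup G/D_2$ and with the following four orbits of edges:
\begin{itemize}
\item the edge $gT_1\in G/T_1$ joins $gB$ to $gD_1$;
\item the edge $gF\in G/F$ joins $gD_1$ to $gA$;
\item the edge $gC_3\in G/C_3$ joins $gA$ to $gD_2$;
\item the edge $gC_2\in G/C_2$ joins $gD_2$ to the involution $gsg^{-1}\in G/D_1$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:trees}
For every non-trivial subgroup $P\subset G$ of prime power order, the fixed set $\Pi^P$ is a non-empty tree.
\end{lemma}

\begin{proof}
We use the following observation. Suppose that $P\subset K\subset G$ and that all $G$-conjugates of $P$ contained in $K$ are conjugate in $K$. Then $(G/K)^P\simeq N_G(P)/N_K(P)$. We go through the cases of Lemma~\ref{lem:Dickson}(4).

If $P=U$, then $\Pi^P$ is the single vertex $B$.

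If $P\subset T_1$ has odd order, then $P$ fixes the vertex $D_1$, two vertices in $G/B$ and two edges in $G/T_1$, and nothing else. Both pairs are indexed by $D_1/T_1$, so $\Pi^P$ is a path of length two.

If $P\subset T_2$ and $|P|\neq3$, then $\Pi^P$ is the single vertex $D_2$. If $P=C_3$, then $N_A(P)=C_3$. The fixed vertices in $G/A$ and the fixed edges in $G/C_3$ are both indexed by $D_2/C_3$, so $\Pi^P$ is a star with centre $D_2$.

If $P=F$, note that neither $B$ nor $D_2$ contains a conjugate of $F$, and that $N_{D_1}(F)=F$. The fixed vertices in $G/D_1$ and the fixed edges in $G/F$ are both indexed by $A/F$, so $\Pi^P$ is a star with centre $A$.

Finally, let $P=\langle t\rangle$. Identify $G/A$ with the set of Sylow $2$-subgroups of $G$. Since $D_1\cap A=F$, the set $G/F$ is then the set of pairs $(t',F')$, where $t'$ is an involution in the Sylow $2$-subgroup $F'$. The vertex $t'$ is fixed if and only if it commutes with $t$. The vertex $F'$ and the edge $(t',F')$ are fixed if and only if $t\in F'$. An involution $t'\neq t$ which commutes with $t$ lies in exactly one such $F'$, namely $\langle t,t'\rangle$. So the fixed part of these three orbits is a tree containing the vertex $t$.

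The involutions of $B$ are conjugate in $B$, and $N_B(P)=T_1$. Hence $P$ fixes two vertices in $G/B$, and each of them is joined to $t$ by one of the two fixed edges in $G/T_1$. The involutions of $D_2$ are conjugate in $D_2$, and $N_{D_2}(C_2)=C_2$. Hence $D_1/P$ acts simply transitively on the fixed vertices in $G/D_2$, and also on the fixed edges in $G/C_2$. So each of these vertices lies on exactly one fixed edge, whose other end is $t$. No edge in $G/C_3$ is fixed. Therefore $\Pi^P$ is obtained from a tree by adding leaves.
\end{proof}

By attaching free orbits of cells to $\Pi$, we obtain a contractible $G$-CW complex $E\supset\Pi$, possibly infinite-dimensional. By Lemma~\ref{lem:trees}, the set $E^P$ is contractible for every subgroup $P$ of prime power order.

The next argument is standard in the theory of Tate--Farrell cohomology, see \cite[X.7]{Bro82}.

\begin{lemma}\label{lem:vanishing}
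For every abelian group $M$ and every $j\geq3$, we have $H^j(E/G,\Pi/G;M)=0$.
\end{lemma}

\begin{proof}
As $G$ acts freely on $E\setminus\Pi$, this group is the Borel cohomology group $H^j_G(E,\Pi;M)$. Let $S$ be a Sylow subgroup of $G$, and let $\Pi_S$ be the union of the trees $\Pi^P$ for $1\neq P\subset S$. Any intersection of these trees is again one of them, so $\Pi_S$ is contractible. Hence $H_S^*(E,\Pi_S;M)=0$.

The group $S$ acts freely on $\Pi\setminus\Pi_S$, and $\Pi$ has dimension one. So $H^{j-1}_S(\Pi,\Pi_S;M)=0$ for $j\geq3$. The exact sequence of the triple $(E,\Pi,\Pi_S)$ now gives $H^j_S(E,\Pi;M)=0$. By transfer, $H^j_G(E,\Pi;M)$ is annihilated by $[G:S]$. This holds for every Sylow subgroup $S$, so the group is zero.
\end{proof}

\subsection{Construction of the bundle}

Let $\Sp(1)\simeq\mathrm{SU}(2)$ be the group of unit quaternions. Consider the right $\HH$-vector space
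\[
W=\{f\colon\widetilde G\to\HH\mid f(-g)=-f(g)\},
\]
on which $\widetilde G$ acts by $(g_0f)(g)=f(g_0^{-1}g)$. Let $W^\infty$ be the direct sum of countably many copies of $W$, and let $\mathcal P\simeq\HH\mathrm P^\infty$ be the space of quaternionic lines in $W^\infty$. The action of $\widetilde G$ on $\mathcal P$ factors through $G$. The tautological line bundle on $\mathcal P$ is a complex $\widetilde G$-vector bundle of rank two, on which $-1\in\widetilde G$ acts as multiplication by $-1$.

\begin{lemma}\label{lem:map from graph}
There exists a $G$-equivariant continuous map $\Pi\to\mathcal P$.
\end{lemma}

\begin{proof}
Let $K\subset G$ be a subgroup and let $\rho\colon\widetilde K\to\Sp(1)$ be a homomorphism with $\rho(-1)=-1$. Set
\[
W_\rho=\{f\in W^\infty\mid kf=f\rho(k)\text{ for all }k\in\widetilde K\}.
\]
This real vector space is infinite-dimensional, because each copy of $W$ contributes the function equal to $\rho(g)^{-1}$ on $\widetilde K$ and to zero elsewhere. The lines $f\HH$ with $f\in W_\rho\setminus\{0\}$ therefore form a non-empty path-connected subset $\mathcal P_\rho$ of $\mathcal P^K$. It only depends on the conjugacy class of $\rho$ in $\Sp(1)$.

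The element $-1$ is the only involution of $\widetilde G$. Hence $\widetilde D_1$ and $\widetilde D_2$ are binary dihedral groups, and $\widetilde A$ is the binary tetrahedral group. Choose embeddings $\rho_{D_1},\rho_{D_2},\rho_A$ of these groups into $\Sp(1)$. Let $\rho_B$ be the composition of the projection $\widetilde B=U\rtimes\widetilde T_1\to\widetilde T_1$ with $\rho_{D_1}$. All four homomorphisms send $-1$ to $-1$. For $K\in\{B,D_1,A,D_2\}$, we map the vertex $K$ to a point of $\mathcal P_{\rho_K}$, and we extend equivariantly to $G/K$.

Consider an edge with stabilizer $L\in\{T_1,F,C_3,C_2\}$. Its two ends are mapped to $\mathcal P_\rho$ and $\mathcal P_{\rho'}$ for two homomorphisms $\rho,\rho'\colon\widetilde L\to\Sp(1)$. If $L=T_1$, then $\rho=\rho'$ by construction. Otherwise, $\rho$ and $\rho'$ are injective, and $\widetilde L$ is the quaternion group of order $8$, or is cyclic of order $6$ or $4$. Each of these groups has a single conjugacy class of injective homomorphisms to $\Sp(1)$. In all cases, the images of the two ends are joined by a path in $\mathcal P^L$. So the map extends equivariantly over the orbit of this edge.
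\end{proof}

\begin{proposition}\label{prop:topological bundle}
Let $X$ be a $G$-CW complex whose stabilizers all have prime power order. Then $X$ carries a complex $\widetilde G$-vector bundle of rank two on which $-1$ acts as multiplication by $-1$.
\end{proposition}

\begin{proof}
We first extend the map of Lemma~\ref{lem:map from graph} to $E$. The space $\mathcal P$ is $3$-connected. The group $G$ acts trivially on its homotopy groups, because $\widetilde G$ acts through the connected group $\Sp(W)$. Since the cells of $E\setminus\Pi$ are permuted freely, the obstructions to an equivariant extension lie in the groups
\[
H^j(E/G,\Pi/G;\pi_{j-1}(\mathcal P)),\qquad j\geq5.
\]
These vanish by Lemma~\ref{lem:vanishing}. So there is an equivariant map $E\to\mathcal P$.

The set $E^P$ is contractible for every stabilizer $P$ of a point of $X$. Hence we can construct an equivariant map $X\to E$ cell by cell. The required bundle is the pullback of the tautological bundle by the composition $X\to E\to\mathcal P$.
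\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:bundle}}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
Let $G=\PSL_2(\F_q)$, so that $|G|<q^3/2$. By Proposition~\ref{prop:stabilizers}, the group $G$ acts holomorphically on some $\C^m$, with $m\leq4|G|^3\leq q^9$, and all stabilizers have prime power order. This action is faithful, because it is non-trivial and $G$ is simple.

By \cite{Ill78}, a smooth manifold with an action of a finite group has the structure of an equivariant CW complex. So Proposition~\ref{prop:topological bundle} gives a topological $\SL_2(\F_q)$-vector bundle of rank two over $\C^m$, on which $-1$ acts as $-1$. By Theorem~\ref{thm:Oka}(4), we can assume that the bundle and the action are holomorphic. By Theorem~\ref{thm:Oka}(1), the underlying holomorphic bundle is trivial. In a trivialization, the action takes the stated form.
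\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) With the notation of Theorem~\ref{thm:bundle}, we let $\SL_2(\F_q)^k$ act holomorphically on $(\C^m)^k\times(\C^2)^{\otimes k}\simeq\C^{km+2^k}$ by
\[
(g_1,\dots,g_k)\cdot(x_1,\dots,x_k,w)=\Big(g_1x_1,\dots,g_kx_k,\ \big(c(g_1,x_1)\otimes\cdots\otimes c(g_k,x_k)\big)w\Big).
\]
The elements acting trivially on $(\C^m)^k$ are exactly those of $\{\pm1\}^k$. Such an element $(\epsilon_1,\dots,\epsilon_k)$ multiplies $w$ by $\epsilon_1\cdots\epsilon_k$. We thus obtain a faithful action of $\Gamma_{q,k}$. Taking the product with a trivial action, we get one on $\C^n$ for every $n\geq kq^9+2^k$.

\medskip

(2) Every non-trivial complex representation of $\SL_2(\F_q)$ has dimension at least $\frac{q-1}2$. Indeed, the upper unipotent subgroup acts non-trivially, since its conjugates generate the group. Moreover, the diagonal matrices permute its non-trivial characters in orbits of length $\frac{q-1}2$.

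A faithful representation of $\Gamma_{q,k}$ has an irreducible constituent on which the central involution acts as $-1$. As a representation of $\SL_2(\F_q)^k$, this constituent is a tensor product $M_1\otimes\cdots\otimes M_k$, and $-1$ acts as $-1$ on every $M_i$. So every $M_i$ is non-trivial, and (2) follows.

\medskip

Finally, let $n$ be large. By the prime number theorem in arithmetic progressions, there is a prime $q\equiv5\pmod{24}$ with $\frac12n^{1/10}\leq q\leq n^{1/10}$. Set $k=\lfloor\log_2n\rfloor-1$. Then $2^k\leq n/2$ and $kq^9\leq n^{9/10}\log_2n\leq n/2$. By (1) and (2),
\[
r(n)\geq\left(\frac{q-1}2\right)^k\geq\left(\frac{n^{1/10}}5\right)^{\log_2n-2}\geq n^{(\log_2n)/11}
\]
for all sufficiently large $n$.
\end{proof}

\begin{remark}\label{rmk:polynomial}
The deduction of Theorem~\ref{thm:main} from Theorem~\ref{thm:bundle} is purely algebraic. By the Quillen--Suslin theorem, an algebraic version of Theorem~\ref{thm:bundle} would only require a polynomial action of $\PSL_2(\F_q)$ on an affine space, together with an algebraic $\SL_2(\F_q)$-vector bundle on which $-1$ acts as $-1$. Any positive rank smaller than $\frac{q-1}2$ would then give a finite group of polynomial automorphisms of some $\C^n$ that does not embed into $\GL_n(\C)$. We do not know whether such a bundle exists.
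\end{remark}

\end{document}
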